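\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\en}{\mathsf{e}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sS}{\mathsf{s}}
\newcommand{\tl}{\tilde\ell}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
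\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Large data scattering for semi-relativistic equations]{Large data
scattering and the sharp energy threshold for semi-relativistic equations
with Yukawa interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that solutions of
$$-i\partial_tu+\sqrt{m^2-\Delta}\,u\pm
\Big(\frac{e^{-\mu|x|}}{|x|}\ast|u|^2\Big)u=0
\ \text{ in }\R^{1+3},\qquad m,\mu>0,$$
scatter in the energy space $H^{1/2}(\R^3)$ for large data without
symmetry. For the repulsive sign this holds whenever
$\la x\ra^{1/2}u(0)\in H^{1/2}$. For the attractive sign and
$m\ge m_0\mu$, with an absolute constant $m_0$, it holds for all such data
of mass at most one and energy below $\mu\|Q\|_{L^2(\R^2)}^2/4\pi$. Here $Q$
is the ground state of the \emph{two-dimensional} cubic Schr\"odinger
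equation, and the threshold is optimal. The proof rests on a virial identity
corrected by the proper time, a flux estimate on a cone whose radius is
determined by the solution, and a sharp Gagliardo--Nirenberg inequality on
spheres.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behaviour of solutions to the
semi-relativistic Hartree equation
\begin{equation}\label{BS}
\begin{split}
-i\partial_tu+\sqrt{m^2-\Delta}\,u+\sigma(V\ast|u|^2)u&=0
\quad\text{in }\R^{1+3},\\
u(0,\cdot)&=f,
\end{split}
\end{equation}
where $m>0$ and $V$ is the Yukawa potential
$$V(x)=\frac{e^{-\mu|x|}}{|x|},\qquad\mu>0.$$
The interaction is repulsive for $\sigma=1$ and attractive for $\sigma=-1$.
The attractive equation is a screened version of the boson star equation,
the mean-field model for gravitating relativistic bosons \cite{ES07}.

The flow preserves the momentum $\la-i\nabla u,u\ra$, the mass
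$M(u)=\|u\|_{L^2}^2$ and the energy
$$E(u)=K(u)+\frac\sigma2\int_{\R^3}(V\ast|u|^2)|u|^2\,dx,\qquad
K(u)=\int_{\R^3}\bar u\sqrt{m^2-\Delta}\,u\,dx .$$
The energy space is therefore $H^{1/2}(\R^3)$.

Lenzmann \cite{L07} showed that \eqref{BS} is locally well-posed in $H^s$
for $s\ge\frac12$, and that solutions persist as long as $K(u)$ stays
bounded. Rougher data were treated in \cite{HL14}. Small data scattering for
power-like potentials goes back to Cho and Ozawa \cite{CO06}, and Pusateri
\cite{P14} proved modified scattering for small data in the Coulomb case.
For the Yukawa potential, Herr and Tesfahun \cite{HT15} proved that small
data in $H^s$ scatter if $s>\frac12$, and if $s>0$ in the radial case. Yang
\cite{Y19} reached $s>\frac14$ under an angular regularity assumption.
Breteaux, Faupin and Grasselli \cite{BFG25} recently obtained scattering and
propagation estimates for small regular data and general short-range
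potentials. To our knowledge, all scattering results for \eqref{BS} in the
literature require small data.

Our purpose is to remove the smallness assumption and, in the attractive
case, to find the energy at which scattering first fails. Let $Q$ be the
positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$ in $\R^2$, and put
$$E_*=\frac{\mu}{4\pi}\|Q\|_{L^2(\R^2)}^2\approx0.93\,\mu .$$

\begin{theorem}[Main Theorem]\label{Main}
There is an absolute constant $m_0$ with the following property. Let
$m,\mu>0$ and $\la x\ra^{1/2}f\in H^{1/2}(\R^3)$. Suppose that either
\begin{enumerate}[(a)]
\item $\sigma=1$, or
\item $\sigma=-1$, $m\ge m_0\mu$, $M(f)\le1$ and $E(f)<E_*$.
\end{enumerate}
Then the solution $u$ of \eqref{BS} is global, and there are
$f_\pm\in H^{1/2}(\R^3)$ with
$$\lim_{t\to\pm\infty}
\big\|u(t)-e^{-it\sqrt{m^2-\Delta}}f_\pm\big\|_{H^{1/2}}=0 .$$
Moreover, $V\ast|u|^2\in L^2(\R^{1+3})$ and
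$\int(V\ast|u|^2)|u|^2\,dx=O(\la t\ra^{-1})$.
\end{theorem}

The constant $E_*$ cannot be increased.

\begin{theorem}\label{Sharp}
Let $\sigma=-1$ and $m,\mu>0$. For every $\varepsilon\in(0,1)$ there is a
Schwartz function $f$ with $M(f)<\varepsilon$ and $E(f)<E_*+\varepsilon$
whose solution is global and does not scatter in either time direction, even
in $L^2$.
\end{theorem}

The threshold does not depend on $m$, and it is not found among stationary
states (see \cite{LZ26} for their binding threshold in the non-relativistic
problem). The data in Theorem \ref{Sharp} are thin discs moving at almost the
speed of light, whose transverse profile is $Q$. A related appearance of the
planar cubic Schr\"odinger equation, inside the Klein--Gordon equation, was
analysed in \cite{KSV12}. Fast travelling waves are also known to obstruct
scattering for half-wave equations \cite{BGLV19}.

\begin{remark}
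The condition $M(f)\le1$ only serves to bound $K$ in terms of $E$. For large
mass the attractive energy is not bounded below. We do not know whether the
weight on $f$ or the restriction $m\ge m_0\mu$ in (b) can be removed, and we
do not treat $m=0$. Because of the weight, Theorem \ref{Main} does not
contain the results of \cite{HT15,Y19}.
\end{remark}

We describe the proof for $\mu=1$. For a free particle with momentum $\xi$
and position $|x|<t$, the quantity
$$t\sqrt{m^2+|\xi|^2}-x\cdot\xi-m\sqrt{t^2-|x|^2}$$
is nonnegative and nonincreasing. The corresponding functional of $u$, with
$t$ times the potential energy added, has a time derivative containing
$-\frac\sigma{4\pi}\|V\ast|u|^2\|_{L^2}^2$. Three difficulties remain.
First, the interaction is instantaneous and can carry energy out of the light
cone. We therefore let the cone grow at a rate chosen by the solution, and
show that its total extra growth is finite. Second, for $\sigma=-1$ the
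interaction has the wrong sign and must be absorbed with the sharp constant.
Third, the space-time bound directly gives convergence only in $L^2$, and we
must exclude that a vanishing amount of mass carries energy to infinite
frequency.

Our functional is a relativistic counterpart of the pseudo-conformal law
\cite{GV80}. It is related to the propagation estimates of \cite{G90} and the
Morawetz estimates of \cite{N99}, and it contains the virial identity used in
\cite{FL07}. We localize the energy by the extension method of \cite{CS07},
and the flux estimate uses a weight in the spirit of Alinhac \cite{A01}.

Section \ref{S2} introduces the local densities and the symbol calculus.
Section \ref{S3} contains the flux and virial estimates. In Section \ref{S4}
we state a key proposition and prove both theorems. The proposition is proved
in Section \ref{S5}, apart from a lemma for the attractive case, which
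occupies Section \ref{S6}.

\section{Notation, the extension and its properties}\label{S2}

\subsection{Notation}
Replacing $u$ by $\mu^{-3/2}u(t/\mu,x/\mu)$ preserves $M$ and divides $m$ and
$E$ by $\mu$, so we take $\mu=1$. By time reversal we only consider $t\ge0$.
We write $D=-i\nabla$, $\omega(\xi)=\sqrt{m^2+|\xi|^2}$, $v=\xi/\omega$, and
also $\omega$ for $\omega(D)$. Set
$$\rho=|u|^2,\quad \Phi=V\ast\rho,\quad w=\omega^{-1}u,\quad
J=\re(\bar uDw),\quad Z=|\nabla w|^2+m^2|w|^2-\rho .$$
Let $k_0(r)=e^{-r}/r$ and $k_1(r)=e^{-r}$. For real $F$ on $\R^2$ or $\R^3$
define
$$[F]_\iota^2=\iint k_\iota(|x-x'|)F(x)F(x')\,dx\,dx',\qquad\iota=0,1 .$$
These are Hilbert norms, since the kernels have positive Fourier transforms.
As $V\ast V=2\pi e^{-|x|}$,
$$I:=[\rho]_1^2=(2\pi)^{-1}\|\Phi\|_{L^2}^2 .$$

We use Kato's inequality
$\int|F|^2|x|^{-1}\le C\||D|^{1/2}F\|_{L^2}^2$ on $\R^2$ and $\R^3$, where
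$C=\pi/2$ on $\R^3$ \cite{H77}. It gives $\|\Phi\|_{L^\infty}\le\frac\pi2K$.
Thus $K\le5E$ if $\sigma=1$ or $M\le1$, and the solution is global. In case
(b) we take $m_0\ge8E_*$, so that
\begin{equation}\label{caseb}
K\le5E_*,\qquad\|\Phi\|_{L^\infty}\le8E_*\le m .
\end{equation}
The constants $C$, and those implied by $\lesssim$, may depend on $m$ and
$f$. They do not depend on $t$ or on the parameters $\Lambda,L$ introduced
below. Constants $C_\Lambda$ may also depend on $\Lambda$.

\subsection{The extension}
For $z>0$ let $U=e^{-z\omega}u$ and $W=\omega U=-\partial_zU$. Then
$(\partial_z^2+\Delta-m^2)U=0$ and $\rho=2\re\int_0^\infty\bar UW\,dz$.
Define the densities
\begin{gather*}
\en=\int_0^\infty\big(|W|^2+|\nabla U|^2+m^2|U|^2\big)dz,\\
\bp=2\re\int_0^\infty\bar W\,DU\,dz,\qquad n=2\int_0^\infty|U|^2dz .
\end{gather*}
Then $\int\en=2\iint|W|^2=K$, and pointwise
$$|\bp|\le\en,\qquad m\rho\le\en,\qquad\rho^2\le2n\en .$$
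By \eqref{caseb}, in both cases
$\frac12\en\le\en+\frac\sigma2\Phi\rho\lesssim\en$. The identity
$\partial_z(|W|^2-|\nabla U|^2-m^2|U|^2)=2\operatorname{div}\re(\bar W\nabla U)$,
tested against $z\chi(x)$, gives
\begin{equation}\label{equi}
\Big|\int\chi\,\en-2\iint\chi|W|^2\Big|
\le\tfrac12\|\nabla\chi\|_{L^\infty}M .
\end{equation}
Since $\re(\bar uDu)-\bp=\nabla\int\im(\bar UW)dz$ and
$\int\im(\bar UW)dx=0$, we have $\int x\cdot\bp=\int x\cdot\re(\bar uDu)$.
With $x\cdot\nabla V=-V-e^{-|x|}$, the virial identity becomes
\begin{equation}\label{virial}
\frac d{dt}\int x\cdot\bp=E-m^2\la w,u\ra+\frac\sigma2I .
\end{equation}
With $\nu=x/\la x\ra$, the flux density is
$$\cL=\en-\nu\cdot\bp=\int_0^\infty
\big(|DU-\nu W|^2+\la x\ra^{-2}|W|^2+m^2|U|^2\big)dz\ge\frac{m^2}2n .$$

A weight $\varphi>0$ is \emph{temperate} if
$\varphi(x)\le C\varphi(x')\la x-x'\ra^{10}$. For a density $F\ge0$ let
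$F_y=\int\la x-y\ra^{-20}F(x)\,dx$. For temperate $\varphi$,
\begin{equation}\label{loc}
\int\varphi(y)F_y\,dy\sim\int\varphi F,\qquad\int\rho_y^2\,dy\sim I,
\qquad\rho_y^2\le2\en_yn_y\lesssim\en_y\cL_y .
\end{equation}

\begin{lemma}\label{transv}
Let $x_\perp$ be coordinates in a plane orthogonal to $y$. Let $\chi$ be
supported in $B(y,100)$ with $\|\chi\|_{C^1}\lesssim1$, and let
$\tilde\Phi=(e^{-|x|/2}|x|^{-1})\ast\rho$. Then
$$\|\la D_\perp\ra^{1/2}(\chi u)\|_{L^2}^2+\sup_{B(y,10)}\tilde\Phi
\lesssim(\en_y\cL_y)^{1/2}.$$
\end{lemma}

\begin{proof}
The first term equals
$2\re\int_0^\infty\la\la D_\perp\ra(\chi U),\chi W\ra dz$. On $\supp\chi$ we
have $|\nu(x)-\nu(y)|\lesssim\la x\ra^{-1}$, and so
$|D_\perp U|\lesssim|DU-\nu W|+\la x\ra^{-1}|W|$. Now apply Cauchy--Schwarz.
The contribution of $B(y,20)$ to $\tilde\Phi$ is bounded by the first term,
by Kato's inequality in $x_\perp$. The remaining contribution is $O(\rho_y)$.
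\end{proof}

Let $r=(z^2+|x|^2)^{1/2}$. The kernel of $e^{-z\omega}$ is
$m^2zK_2(mr)/(2\pi^2r^2)$, with $K_2$ the modified Bessel function. Hence
the kernels of $e^{-z\omega}$ and $z\omega e^{-z\omega}$ are bounded by
$C_1zr^{-4}e^{-mr/2}$, with $C_1$ absolute. Put
$$\cM F=2C_1\sup_{z>0}\,(zr^{-4}e^{-mr/4})\ast|F| .$$
This is dominated by a local Hardy--Littlewood maximal function plus a
convolution with an exponentially decaying kernel. So $\cM$ is bounded on
$L^2(\varphi\,dx)$ for temperate $\varphi$, uniformly in $m$ when $m\ge1$.
From $|U|\le\min(\cM u,z^{-1}\cM w)$ we get
\begin{equation}\label{nmax}
n\le4\,\cM u\,\cM w .
\end{equation}

\subsection{Symbol calculus}
Let $d(x)\ge\max(1,1/m)$ be $1$-Lipschitz. Let $\varphi$ be temperate, with
$\varphi(x)\sim\varphi(x')$ for $|x-x'|\le d(x)/2$. We write
$c\in S_d(\varphi\omega^k)$ if
$$|\partial_x^{i}\partial_\xi^{j}c|
\lesssim\varphi\,d^{-|i|}\omega^{k-|j|}$$
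for all multi-indices $i,j$, and we drop the subscript when $d$ is constant.
$\Op$ denotes Weyl quantization. We use the calculus for the metric
$d^{-2}dx^2+\omega^{-2}d\xi^2$ \cite[Theorems 18.5.4 and 18.6.3]{Ho} in the
following form. Let $B_j=\Op(c_j)$.
\begin{itemize}
\item The symbols of $B_1B_2+B_2B_1$ and $B_1B_2B_1$ are $2c_1c_2$ and
$c_1^2c_2$, up to errors whose weight is smaller by a factor $(d\omega)^{-2}$.
\item The symbol of $i[B_1,B_2]$ is $\{c_1,c_2\}$, up to an error whose
weight is that of $c_1c_2$ times $(d\omega)^{-3}$.
\item If $c\in S_d(\varphi)$, then
$|\la\Op(c)F,F\ra|\lesssim\int\varphi|F|^2$.
\end{itemize}
We also use the commutator theorem of Calder\'on and Coifman--Meyer
\cite{CM78}:
\begin{equation}\label{cald}
\|[\phi,B]\|_{L^2\to L^2}\lesssim\|\phi\|_{W^{1,\infty}},
\qquad B\in\Op S(\omega).
\end{equation}
The symbols $e^{-z\omega}$ are bounded in $S((1+z\omega)^{-1})$, uniformly in
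$z$. Therefore
\begin{equation}\label{zint}
\int_0^\infty e^{-z\omega}\Op(c)e^{-z\omega}dz\in\Op S(\varphi\omega^{k-1})
\qquad\text{if }c\in S(\varphi\omega^k).
\end{equation}
In particular $\int\la x\ra\en\lesssim\|\la x\ra^{1/2}u\|_{H^{1/2}}^2$.
Differentiating $\la BU,U\ra$ in $z$ gives
\begin{equation}\label{zid}
\la Bu,u\ra=\int_0^\infty\la(B\omega+\omega B)U,U\ra\,dz .
\end{equation}

\begin{lemma}\label{calc}
Let $c=c(x)$ be real.
\begin{enumerate}[(a)]
\item If $c\in S_d(\varphi)$, then
$|\int cZ|\lesssim\int\varphi d^{-2}|w|^2$.
\item If $c$ minus a constant lies in $S_d(\varphi d)$, then
$$\Big|\la i[\omega,c]u,u\ra-\int\nabla c\cdot J\Big|
\lesssim\int\varphi d^{-2}|w|^2.$$
\item If $c\in S(\varphi)$, then
$|\int c\re(\bar uw)|\lesssim\int\varphi n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathbf v=(\xi,m)/\omega$, a unit vector. The expressions in (a) and (b)
are the quadratic forms of
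$$\sum_j\mathbf v_j(D)\,c\,\mathbf v_j(D)-c\quad\text{and}\quad
i[\omega,c]-\tfrac12\big(\nabla c\cdot v(D)+v(D)\cdot\nabla c\big).$$
Both operators have symbols in $S_d(\varphi d^{-2}\omega^{-2})$, and it
remains to write $u=\omega w$. Part (c) follows from \eqref{zid} with
$B=c\,\omega^{-1}$.
\end{proof}

\section{Flux and virial estimates}\label{S3}

In this section $u$ is as in Theorem \ref{Main}, and $T=T(t)$ is a $C^1$
function with
$$\dot T=1+s,\qquad s\ge0 .$$

\subsection{The flux through a cone}
Fix a smooth $a_0>0$ with $a_0(r)=1$ for $r\le0$ and $a_0(r)=r^{-3/2}$ for
$r\ge2$. Let $\alpha_0(r)=\int_r^\infty a_0$. Define the temperate weights
$a=a_0(T-\la x\ra)$ and $\alpha=\alpha_0(T-\la x\ra)$, and
$$\cE=\int\alpha\Big(\en+\frac\sigma2\Phi\rho\Big)\sim\int\alpha\en,
\qquad\cF=\int a\cL .$$

\begin{lemma}\label{flux}
We have
$$\dot\cE+\frac s2\int a\en+\frac12\cF\le C\int a(y)\,\en_y\rho_y^2\,dy .$$
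\end{lemma}

\begin{proof}
Integration by parts in $\R^3\times(0,\infty)$ gives
$$\frac d{dt}\int\alpha\en=\int\alpha_t\en
-2\re\iint\nabla\alpha\cdot\nabla\bar U\,U_t
+2\re\int\alpha\,\overline{\omega u}\,u_t .$$
Here $U_t=-iW-i\sigma e^{-z\omega}(\Phi u)$ and
$2\re(\overline{\omega u}\,u_t)=-\sigma\Phi\rho_t$. Also $\nabla\alpha=a\nu$
and $\alpha_t=-(1+s)a$. Adding the derivative of
$\frac\sigma2\int\alpha\Phi\rho$, we obtain
\begin{equation}\label{fluxid}
\begin{split}
\dot\cE+\cF+s\int a\Big(\en+\frac\sigma2\Phi\rho\Big)
={}&-\frac\sigma2\int a\Phi\rho+\sigma\re\la\Phi u,Bu\ra\\
&+\frac\sigma2\la i[\omega,\Theta]u,u\ra,
\end{split}
\end{equation}
where
$$B=2\int_0^\infty e^{-z\omega}\,a\nu\cdot D\,e^{-z\omega}dz,\qquad
\Theta(x)=\int V(x-x')\big(\alpha(x')-\alpha(x)\big)\rho(x')\,dx' .$$
By \eqref{zint} we have $B\in\Op S(a)$, and so
$\|Bu\|_{L^2(B(y,1))}\lesssim a(y)\rho_y^{1/2}$. Next,
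$|\alpha(x')-\alpha(x)|\lesssim a(x)|x-x'|\la x-x'\ra^{3/2}$, which implies
$|\Theta|+|\nabla\Theta|\lesssim a\tilde\Phi$. Split $\Theta$ by a partition
of unity at unit scale. To each piece apply \eqref{cald} and the exponential
decay of the kernel of $\omega$ off the diagonal. All three terms on the
right of \eqref{fluxid} are then bounded by
$$C\int a(y)\rho_y\sup_{B(y,10)}\tilde\Phi\,dy
\le C\int a(y)\rho_y(\en_y\cL_y)^{1/2}dy,$$
by Lemma \ref{transv}. Young's inequality and \eqref{loc} finish the proof.
\end{proof}

\begin{remark}
Identities such as \eqref{virial} and \eqref{fluxid} are first derived for
Schwartz data, which stay in the Schwartz class because $m>0$. They extend to
our data by continuous dependence in $H^{1/2}$. Indeed, the above computation
with a smooth version of $(|x|-r)_+$ in place of $\alpha$ shows that
$\int_{|x|>2r}|x|\en\to0$ as $r\to\infty$, uniformly along the approximation
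and locally uniformly in time.
\end{remark}

The next lemma bounds the transfer of energy between frequencies.

\begin{lemma}\label{force}
Let $B=B(D)$ be a multiplier with symbol in $S(\omega)$, and let
$\|\chi\|_{C^1}\lesssim1$. Then
$$|\la[\Phi,B]\chi u,\chi u\ra|\lesssim I+\sum_k\en_k\cL_k,$$
where $k$ runs over the points of $\Z^3$ within distance $2$ of $\supp\chi$.
\end{lemma}

\begin{proof}
Take any orthogonal coordinates $(x_1,x_\perp)$, and write $L^pL^q$ for
$L^p_{x_1}L^q_{x_\perp}$. The norm
$\|F\|_Y=\|\la D_\perp\ra^{1/2}F\|_{L^2}$ controls $\|F\|_{L^2L^4}$. We claim
that
\begin{equation}\label{flat}
|\la[V\ast\varrho,B]F,F'\ra|\lesssim\|\varrho\|_{L^1L^2}\|F\|_Y\|F'\|_Y .
\end{equation}
Let $\|\varrho\|_{L^1L^2}=1$ and $\phi=V\ast\varrho$. Let the subscript
$j\ge0$ denote inhomogeneous Littlewood--Paley pieces. The Fourier transform
of $V$ in $x_\perp$ is
$2\pi\la\xi_\perp\ra^{-1}e^{-\la\xi_\perp\ra|x_1|}$, so
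$\|\nabla\phi\|_{L^\infty L^2}\lesssim1$. Bernstein's inequality in $x_1$
gives $\|\phi_j\|_{L^2}\lesssim2^{-3j/2}$.

Consider $\la[\phi,B]F_j,F'_{j'}\ra$. If $|j-j'|\le3$, we may truncate $B$ to
frequencies $\sim2^j$. Its kernel then has a uniformly bounded first moment,
and the term is bounded by
$C\|\nabla\phi\|_{L^\infty L^2}\|F_j\|_Y\|F'_{j'}\|_Y$. If $j<j'-3$, only
frequencies $\sim2^{j'}$ of $\phi$ contribute. H\"older's inequality, with
$\|F_j\|_{L^\infty L^4}\lesssim2^{j/2}\|F_j\|_Y$, gives the bound
$C2^{(j-j')/2}\|F_j\|_Y\|F'_{j'}\|_Y$. The remaining case is symmetric.
Summing proves \eqref{flat}.

Now write $\chi u=\sum_kF^k$ by a partition of unity, with $F^k$ supported in
$B(k,2)$, and consider $\la[\Phi,B]F^k,F^{k'}\ra$. Suppose $|k-k'|\le10$.
The part of $\Phi$ generated by $\rho1_{B(k,30)}$ contributes
$O(\en_k\cL_k)$, by \eqref{flat} and Lemma \ref{transv} with $y=k$. The rest
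of $\Phi$ has $C^1(B(k,20))$ norm $O(\rho_k)$, and it contributes
$O(\rho_k^2)$ by \eqref{cald}. If $|k-k'|>10$, the decay of the kernel of $B$
gives the bound
$$C|k-k'|^{-10}\|\Phi\|_{L^2(B(k,2)\cup B(k',2))}(\rho_k\rho_{k'})^{1/2}.$$
These last two contributions sum to $O(I)$.
\end{proof}

\subsection{The proper time weight}\label{S32}
Let $\Lambda\ge1$. Let $L$ be large depending on $\Lambda$, and assume
$T\ge L^2$. Fix smooth functions $0<\theta_0\le1$ and $0\le\psi_0\le1$ such
that
\begin{itemize}
\item $\theta_0=1$ on $[-3,\infty)$ and $\theta_0(r)=r^{-2}$ for $r\le-4$;
\item $\psi_0=1$ on $[-2,2]$ and $\supp\psi_0\subset(-3,3)$.
\end{itemize}
The function $q(r)=1+\int_{-\infty}^r(\theta_0+\Lambda\psi_0)$ equals
$r+c_\Lambda$ for $r\ge3$, with $c_\Lambda>0$. Define
\begin{gather*}
\ell=T-|x|,\qquad\tl=Lq(\ell/L),\qquad R=T+c_\Lambda L,\\
\eta=\Big(1-\frac{\tl}R\Big)\frac x{|x|},\qquad\beta=\sqrt{1-|\eta|^2},
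\qquad\lambda=\frac m\beta,\qquad b=mR\beta .
\end{gather*}
For $\ell\ge3L$ we have $\eta=x/R$ and $b=m\sqrt{R^2-|x|^2}$. There $\lambda$
is the energy of a particle with velocity $x/R$. We also put
\begin{gather*}
\theta=\theta_0(\ell/L),\qquad\psi=\psi_0(\ell/L),\qquad
\gamma=\theta+\Lambda\psi,\\
\kappa=\la(|\ell|-L)_+\ra^{-4},\qquad d=\big(L^2+(T-\la x\ra)^2\big)^{1/2}.
\end{gather*}
Direct computation gives $L\le\tl\le R$ and
\begin{gather}
\beta^2=\frac{\tl(1+|\eta|)}R,\qquad|R\eta-x|\le C_\Lambda L+\ell_-,
\label{geom}\\
\partial_Tb=\gamma\lambda|\eta|+\lambda(1-|\eta|)\ge0,\qquad
\nabla b=-\gamma\lambda\eta,\label{db}
\end{gather}
where $\ell_-=\max(-\ell,0)$. Since $\tl\ge L$ and
$|\nabla\tl|\le1+\Lambda\le L$, the weights $\lambda$, $\theta$, $\kappa$,
$d$ are temperate with absolute constants. Moreover, with constants
$C_\Lambda$,
$$\eta\in S_d(1),\qquad\lambda\in S_d(\lambda),\qquad\gamma\in S_d(\theta),
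\qquad b-b|_{|x|=\infty}\in S_d(\theta\lambda d).$$

Let $g=\lambda w$. Two nonnegative densities measure how far the velocity of
the solution is from $\eta$:
\begin{align*}
\fb&=\en-\eta\cdot\bp-m\beta\rho
=\int_0^\infty\big(|DU-\eta W|^2+|mU-\beta W|^2\big)dz,\\
\fh&=\frac\lambda2\big(|Dw-\eta u|^2+|mw-\beta u|^2\big)
\ge\frac{m^2}{2\lambda}|g-u|^2 .
\end{align*}
Expanding $\fh$ and using \eqref{db}, we find the pointwise identity
\begin{equation}\label{point}
\rho\,\partial_Tb+\nabla b\cdot J=\gamma\big(\fh+m^2\re(\bar uw)\big)
+(1-\gamma)\frac{m^2\rho}{\lambda(1+|\eta|)}-\frac{\gamma\lambda}2Z .
\end{equation}
Finally, set
\begin{gather*}
\cH=\int\theta\fh,\qquad\cX=\int(1-\theta)\frac\rho\lambda,\qquad
\cR=\int\theta d^{-2}\,\frac{|g|^2+\rho}\lambda,\\
\cQ=\int\rho\,\partial_Tb+\la i[\omega,b]u,u\ra-m^2\la w,u\ra .
\end{gather*}

\begin{lemma}\label{diss}
For all $A\ge1$,
\begin{align}
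\cR&\le CL^{-1/2}(\cH+\cF),\label{d1}\\
\cQ&\ge(1-C_\Lambda L^{-1/2})\cH
+\frac{m^2\Lambda}4\int\psi\frac{|g|^2}\lambda+\frac{m^2}2\cX-C\cF,
\label{d2}\\
\int\kappa n&\le\frac CA\cH
+CA\Big(\int\psi\frac{|g|^2}\lambda+\cR\Big).\label{d3}
\end{align}
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{gu}
\frac{|g|^2+\rho}\lambda\le\frac2{m^2}\fh+2\re(\bar uw).
\end{equation}
Since $\theta d^{-2}\in S(L^{-1/2}a)$, Lemma \ref{calc}(c) gives \eqref{d1}.

By \eqref{point} and Lemma \ref{calc}(a),(b), the quantity $\cQ$ equals, up
to an error of size $C_\Lambda\cR$, the integral of
$$\theta\fh+\Lambda\psi\Big(\fh+m^2\re(\bar uw)
-\frac{m^2\rho}{\lambda(1+|\eta|)}\Big)
+(1-\theta)m^2\Big(\frac\rho{\lambda(1+|\eta|)}-\re(\bar uw)\Big).$$
Since $1-\theta\in S(a)$, the last term contributes at least
$\frac{m^2}2\cX-C\cF$. By \eqref{gu}, the first bracket is at least
$\frac{m^2}{2\lambda}(|g|^2-(1-|\eta|)\rho)$. On $\supp\psi$ we have
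$1-|\eta|\le C_\Lambda/L$, and $\rho\le2|g|^2+2|g-u|^2$. Together with
\eqref{d1} this proves \eqref{d2}.

By \eqref{nmax} and the weighted bounds for $\cM$,
$$\int\kappa n\le C\int\frac\kappa\lambda\big(A^{-1}\rho+A|g|^2\big).$$
Now \eqref{d3} follows from $\rho\le2|g|^2+2|g-u|^2$, $\kappa\le C\theta$ and
$\kappa\le\psi+C\theta d^{-2}$.
\end{proof}

\section{Proof of the Main Theorem}\label{S4}

We deduce Theorem \ref{Main} from the following global bounds, which are
proved in Section \ref{S5}.

\begin{proposition}\label{key}
Under the assumptions of Theorem \ref{Main}, there are $\Lambda$, $L$ and a
function $T\in C^1([0,\infty))$ with $T(0)=L^2$ and $s=\dot T-1\ge0$ such
that
\begin{gather*}
\int_0^\infty(I+\cH+\cF+\cX+\cR+s)\,dt<\infty,\\
\sup_{t\ge0}\Big(\cE+R\int\fb+R\,[\rho]_0^2\Big)<\infty .
\end{gather*}
\end{proposition}

\subsection*{Proof of Theorem \ref{Main}}
The last two assertions of the theorem are contained in the proposition.
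Note that $T-t$ and $R-t$ are bounded. In this proof constants may depend on
$\Lambda$ and $L$.

\emph{Step 1: convergence in $L^2$.} The Hessian of $\omega$ is
nondegenerate. Hence the kernel of $e^{-it\omega}$, smoothly truncated to
$|\xi|\lesssim N$, is $O_N(\la t\ra^{-3/2})$. A $TT^*$ argument gives
$\|e^{-it\omega}F\|_{L^2_tL^\infty_x}\le C_N\|F\|_{L^2}$ if $\hat F$ is
supported in $|\xi|\le N$. For such $F$, Duhamel's formula yields
$$|\la e^{it\omega}u(t)-e^{it'\omega}u(t'),F\ra|
\le C_N\|\Phi\|_{L^2([t',t]\times\R^3)}\|f\|_{L^2}\|F\|_{L^2}.$$
Since $\Phi\in L^2_{t,x}$ and $u$ is bounded in $H^{1/2}$, the function
$e^{it\omega}u(t)$ converges to some $f_+$, strongly in $L^2$ and weakly in
$H^{1/2}$. As $e^{it\omega}(x/t)e^{-it\omega}=x/t+v(D)$, it follows that
\begin{equation}\label{asv}
\int\varphi(x/t)\rho\,dx\longrightarrow\la\varphi(v(D))f_+,f_+\ra
\end{equation}
for bounded continuous $\varphi$. It remains to prove
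\begin{equation}\label{goal}
\limsup_{t\to\infty}K(u(t))\le K(f_+).
\end{equation}

\emph{Step 2: no energy stays near the cone.} Let
$\chi=\chi_0(t-\la x\ra)$ with real $\chi_0\in C_c^\infty(\R)$. We claim that
\begin{equation}\label{layer}
K(\chi u(t))\to0 .
\end{equation}
Let $\omega_N$ be $\omega$ times a smooth cutoff to $|\xi|\ge N$. These
symbols are bounded in $S(\omega)$ uniformly in $N\ge1$, and
$\omega\le\omega_N+CN$. We have
$$\frac d{dt}\la\omega_N\chi u,\chi u\ra
=\la Bu,u\ra+\sigma\la i[\Phi,\omega_N]\chi u,\chi u\ra,$$
where $B=\partial_t(\chi\omega_N\chi)+i[\omega,\chi\omega_N\chi]$. Since
$a\sim1$ on $\supp\chi$, the last term is $O(I+\cF)$ by Lemma \ref{force}.

The symbol of $B$ is $2\chi\chi_t\omega_N(1-\nu\cdot v)$ modulo
$S(a\omega^{-1})$. The vector
$\mathbf c=(\xi-\nu\omega,\la x\ra^{-1}\omega,m)$ satisfies
$|\mathbf c|^2=2\omega^2(1-\nu\cdot v)$. Therefore
$$B\omega+\omega B=\sum_j\Op(\mathbf c_j)
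\Op(2\chi\chi_t\omega_N/\omega)\Op(\mathbf c_j)\quad\text{modulo }\Op S(a).$$
Moreover, $\Op(\mathbf c)U$ differs from $(DU-\nu W,\la x\ra^{-1}W,mU)$ by an
operator of order zero applied to $U$. So \eqref{zid} gives
$|\la Bu,u\ra|\lesssim\cF$. Thus, for $t\ge t_1$,
$$K(\chi u(t))\le\la\omega_N\chi u,\chi u\ra(t_1)
+C\int_{t_1}^\infty(I+\cF)\,dt+CN\|\chi u(t)\|_{L^2}^2,$$
with $C$ independent of $N$. Since $|v|<1$, \eqref{asv} implies
$\|\chi u(t)\|_{L^2}\to0$. Letting $t\to\infty$, then $N\to\infty$, and then
$t_1\to\infty$ proves \eqref{layer}.

\emph{Step 3: the limit of $\int\lambda\rho$.} We claim that
\begin{equation}\label{hub}
\limsup_{t\to\infty}\int\lambda\rho\le K(f_+).
\end{equation}
Choose a smooth $\Gamma$ with $0\le\Gamma'\le1$, $\Gamma=0$ on $[0,1]$ and
$\Gamma(r)=r-2$ for large $r$. Let $\Gamma_N=N\Gamma(\lambda/N)$. Then
$\lambda\le\min(\lambda,2N)+\Gamma_N$, and $\Gamma_N$ minus its value at
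spatial infinity is bounded in $S_d(\theta\lambda d)$, uniformly in $N$.

From $\lambda=m^2R/b$ we get $\partial_T\lambda\le\lambda/R\le m$ and, by
\eqref{point},
$$\rho\,\partial_T\lambda+\nabla\lambda\cdot J=\frac\lambda b
\Big(\frac{\gamma m^2}\lambda\re\big(\bar u(u-g)\big)-\gamma\fh
+(1-\gamma)\frac{m^2|\eta|\rho}{\lambda(1+|\eta|)}
+\frac{\gamma\lambda}2Z\Big).$$
Here $\lambda/b\le1/\tl$. The first three terms together are therefore at most
$$C\theta\fh+C(\theta\tl^{-2}+1-\theta)\rho/\lambda,$$
and $\theta\tl^{-2}\lesssim\theta d^{-2}+1-\theta$. Multiply by
$\Gamma'(\lambda/N)$, integrate, and use Lemma \ref{calc}(a),(b). This gives
$$\frac d{dt}\int\Gamma_N\rho\le C(\cH+\cX+\cR+s)$$
with $C$ independent of $N$. At any fixed time, $\Gamma_N\equiv0$ for large
$N$. Hence Proposition \ref{key} yields
$$\lim_{N\to\infty}\limsup_{t\to\infty}\int\Gamma_N\rho=0 .$$
On the other hand, let $\varphi(y)=\min(m(1-|y|^2)_+^{-1/2},2N)$. Then
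$\min(\lambda,2N)-\varphi(x/t)\to0$ uniformly in $x$, and
$\varphi(v(\xi))\le\omega(\xi)$. So \eqref{hub} follows from \eqref{asv}.

\emph{Step 4: conclusion.} Let $\ell_0\ge3L$, and split $K=2\iint|W|^2$ into
three regions. The region $\ell\le-\ell_0$ contributes $O(\ell_0^{-1})$,
because $\cE$ is bounded.

For $|\ell|\le\ell_0$, take $\chi$ as in Step 2 with $\chi=1$ on
$|\ell|\le2\ell_0$. By \eqref{layer} and the decay of the kernel of
$\omega e^{-z\omega}$, this region contributes $O(\ell_0^{-1})+o(1)$ as
$t\to\infty$.

For $\ell\ge\ell_0$ we use \eqref{geom} and write
$$2\int|W|^2dz=\lambda\rho-2\re\int\bar W(\lambda U-W)\,dz,\qquad
\int|\lambda U-W|^2dz\le\frac{\fb}{\beta^2}\le\frac{R\fb}{\ell_0}.$$
As $R\int\fb$ is bounded, this region contributes at most
$\int\lambda\rho+C\ell_0^{-1/2}$. Now \eqref{goal} follows from \eqref{hub}
on letting $\ell_0\to\infty$.\qed

\subsection*{Proof of Theorem \ref{Sharp}}
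We recall Weinstein's inequality \cite{W83}, which in our notation reads
\begin{equation}\label{GN}
2\pi E_*\|G\|_{L^4(\R^2)}^4
\le\|G\|_{L^2(\R^2)}^2\|\nabla G\|_{L^2(\R^2)}^2,
\end{equation}
with equality for $G=Q$. We use a conserved quantity of the kind minimized by
the travelling waves of \cite{FJL07}.

Fix $E_0\in(E_*,E_*+\varepsilon)$. Let $\phi_1\in C_c^\infty(\R)$ and
$Q_1=Q/\|Q\|_{L^2}$ both have unit $L^2$ norm, and put
$$\phi(x)=\delta^{1/2}\phi_1(x_1/\delta)\,Q_1(\delta x_\perp),\qquad
f=(E_0/N)^{1/2}e^{iNx_1}\phi .$$
Since $\int V\,dx_\perp=2\pi e^{-|x_1|}$, as $\delta\to0$ we have
$$[\,|\phi|^2]_0^2=(1+o(1))\,2\pi\delta^2\|Q_1\|_{L^4}^4
=(1+o(1))\,E_*^{-1}\|\nabla_\perp\phi\|_{L^2}^2 .$$
Fix $\delta$ so that $E_0[\,|\phi|^2]_0^2>\|\nabla_\perp\phi\|_{L^2}^2$. As
$N\to\infty$, we have $M(f)\to0$ and $E(f)\to E_0$.

Let $\xi_0=(N,0,0)$ and
$$B(\xi)=\omega(\xi)-\omega(\xi_0)-v(\xi_0)\cdot(\xi-\xi_0).$$
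Then $0\le NB(\xi_0+\xi)\le\frac12|\xi|^2$ and
$NB(\xi_0+\xi)\to\frac12|\xi_\perp|^2$. The quantity
$\la B(D)u,u\ra-\frac12[\rho]_0^2$ is a linear combination of energy,
momentum and mass, so it is conserved. Multiplied by $N^2$, it tends to
$$\tfrac12E_0\big(\|\nabla_\perp\phi\|_{L^2}^2-E_0[\,|\phi|^2]_0^2\big)<0 .$$
Hence, for large $N$, $[\rho(t)]_0$ is bounded away from zero for all $t$. If
$u$ approached a free wave in $L^2$, then the $H^{1/2}$ bound and dispersion
would give $[\rho]_0\lesssim\|u\|_{L^{12/5}}^2\to0$, a contradiction.\qed

\section{Proof of Proposition \ref{key}}\label{S5}

For the attractive sign we need the following lemma, proved in Section
\ref{S6}. The notation is that of Section \ref{S32}.

\begin{lemma}\label{keylemma}
There is an absolute constant $m_0$ such that, in case (b), the following
holds for some $\varepsilon>0$ depending only on $E_*-E(f)$. If $L$ is large
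depending on $\Lambda$, $m$ and $f$, and $T\ge L^2$, then
\begin{align*}
\tfrac12[\rho]_0^2&\le(1-\varepsilon)\int\fb+C_\Lambda R^{-2},\\
\tfrac12[\rho]_1^2&\le(1-\varepsilon)\cH+C\cF+C_\Lambda(\cR+R^{-3/2}).
\end{align*}
\end{lemma}

After decreasing $\varepsilon$, we thus have in both cases (a) and (b)
\begin{align}
\int\fb+\frac\sigma2[\rho]_0^2
&\ge\varepsilon\Big(\int\fb+[\rho]_0^2\Big)-C_\Lambda R^{-2},\label{c1}\\
\cH+\frac\sigma2I
&\ge\varepsilon(\cH+I)-C\cF-C_\Lambda(\cR+R^{-3/2}).\label{c2}
\end{align}

Define $T$ by the ordinary differential equation
$$\dot T=1+s,\qquad s=\Lambda_1\int\kappa n\,dx,\qquad T(0)=L^2 .$$
The right-hand side is bounded, continuous in $t$ and Lipschitz in $T$. We
choose the constants in the order $\Lambda_1$, $A$, $\Lambda$, $L$.

\subsection{The flux}
Suppose that $\cE\le L^{3/4}$ at some time. We split the integral
$\int a(y)\en_y\rho_y^2\,dy$ of Lemma \ref{flux} into three regions, using
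\eqref{loc} in each.
\begin{itemize}
\item If $\ell(y)\ge L$, then $a(y)\le CL^{-3/2}$. The contribution is at
most $CL^{-3/2}I$.
\item If $|\ell(y)|\le L$, then $\rho_y^2\le Cn_y\le C\int\kappa n$. The
contribution is at most $C\Lambda_1^{-1}s\int a\en$.
\item If $\ell(y)\le-L$, then $\en_y\le C\cE/\alpha(y)\le CL^{-1/4}$ and
$\rho_y^2\le C\cL_y$. The contribution is at most $CL^{-1/4}\cF$.
\end{itemize}
Fix $\Lambda_1$ so that the second contribution is absorbed by the left-hand
side in Lemma \ref{flux}. For large $L$ the third is absorbed as well, and
\begin{equation}\label{F}
\dot\cE+\tfrac14\cF\le CL^{-3/2}I\qquad\text{whenever }\cE\le L^{3/4}.
\end{equation}
Since $\alpha\lesssim\la x\ra$ at $t=0$, we have $\cE(0)\le C$.

\subsection{The virial functional}
Let
$$\cG=RE-\int x\cdot\bp-\int b\rho .$$
By \eqref{virial} and \eqref{db},
$$\dot\cG=s\Big(E-\int\rho\,\partial_Tb\Big)-\cQ-\frac\sigma2I
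\le sE-\cQ-\frac\sigma2I .$$
By \eqref{d3}, we can choose first $A$ and then $\Lambda$ so that
$$(E+1)s\le\frac\varepsilon4\cH
+\frac{m^2\Lambda}4\int\psi\frac{|g|^2}\lambda+C_\Lambda\cR .$$
Thus the term with $\Lambda$ in \eqref{d2} pays for the motion of the cone.
Combining this with \eqref{d1}, \eqref{d2} and \eqref{c2}, we get for large
$L$
\begin{equation}\label{G}
\dot\cG+s+\frac\varepsilon2(\cH+I)+\frac{m^2}2\cX
\le C\cF+C_\Lambda R^{-3/2}.
\end{equation}
Next, by the definition of $\fb$,
$$\cG=R\Big(\int\fb+\frac\sigma2[\rho]_0^2\Big)+\int(R\eta-x)\cdot\bp .$$
Therefore \eqref{c1}, \eqref{geom} and $\ell_-\lesssim\alpha$ give
\begin{equation}\label{Glow}
\cG\ge\varepsilon R\Big(\int\fb+[\rho]_0^2\Big)-C_\Lambda L-C\cE .
\end{equation}
Also, $\cG(0)\le CL^2$.

\subsection{The bootstrap}
Suppose that $\cE\le L^{3/4}$ on $[0,t]$. Integrating \eqref{F} gives
$$\cE(t)+\frac14\int_0^t\cF\le C+CL^{-3/2}\int_0^tI .$$
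Integrating \eqref{G}, and using \eqref{Glow} and $R\ge L^2+t$, gives
$$\frac\varepsilon2\int_0^tI\le CL^2+C\cE(t)+C\int_0^t\cF
\le CL^2+CL^{-3/2}\int_0^tI .$$
For large $L$ we conclude that $\int_0^tI\le CL^2$, and hence
$$\cE(t)\le CL^{1/2}\le\tfrac12L^{3/4}.$$
By continuity, these bounds hold for all $t\ge0$. The remaining assertions of
Proposition \ref{key} follow from \eqref{F}, \eqref{G}, \eqref{Glow} and
\eqref{d1}.\qed

\section{Proof of Lemma \ref{keylemma}}\label{S6}

In this section $C$, $c$ and the constants in $\lesssim$ are \emph{absolute}.
This is possible by \eqref{caseb}. The constants $C_\delta$ and $C_\Lambda$
may depend on $m$ and on a small parameter $\delta$, which is fixed at the end
in terms of $E_*-E$.

\subsection{A planar inequality}
The next lemma is a version of \eqref{GN} with a remainder. The remainder
comes from the smoothing by $k_\iota$. It will absorb both the relativistic
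corrections and the difference between $K$ and $E$.

\begin{lemma}\label{planar}
There are absolute constants $c\in(0,1)$ and $m_1\ge1$ with the following
property. Let $\iota\in\{0,1\}$ and $m'\ge m_1$. Let $G\in H^1(\R^2)$,
$H,\Xi\in L^2(\R^2)$ and $\varrho$ be nonnegative functions with
\begin{equation}\label{hyp}
G\le H+\Xi,\qquad\varrho\le\min(H,G+\Xi)\,(G+\iota\Xi).
\end{equation}
Put $\sk=\|H\|_{L^2}^2$ and
$\sS=\|\nabla G\|_{L^2}^2+m'^2\|\Xi\|_{L^2}^2$. Then
$$E_*[\varrho]_\iota^2\le\sS\,\big(\sk-c\min(\sS,\sk)\big).$$
\end{lemma}

\begin{proof}
Let $p=\|\nabla G\|_{L^2}^2$ and $\tau=\|\Xi\|_{L^2}$, and let $\tau_0$ be a
small absolute constant. The Hardy--Littlewood--Sobolev inequality gives
$[F]_0\lesssim\|F\|_{L^{4/3}}$, and clearly $[F]_1\le\|F\|_{L^1}$.

Suppose first that $\tau\ge\tau_0\|G\|_{L^2}$. For $\iota=0$,
$$[\varrho]_0^2\lesssim\sk\|G\|_{L^4}^2
\lesssim\tau_0^{-1}\sk\,\tau\sqrt p\le\frac{\sk\sS}{\tau_0m'}.$$
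For $\iota=1$, we have
$[\varrho]_1^2\le\sk\|G+\Xi\|_{L^2}^2\lesssim\sk\sS/(\tau_0m')^2$. In both
cases the claim follows when $m'$ is large.

Otherwise, by homogeneity, we may assume $\|G\|_{L^2}=1$ and $\tau\le\tau_0$.
On $\R^2$ the Fourier transforms of $k_0$ and $k_1$ are $2\pi\la\xi\ra^{-1}$
and $2\pi\la\xi\ra^{-3}$. We have $|\widehat{G^2}|\le1$, and
$\int|\widehat{G^2}|^2\le2\pi p/E_*$ by \eqref{GN}. Under these two
constraints, $\int\la\xi\ra^{-1}|\widehat{G^2}|^2$ is largest for the
indicator of a centred disc. Hence
$$[G^2]_\iota^2\le\sqrt{1+2p/E_*}-1
\le\frac p{E_*}\big(1-c_1\min(p,1)\big)$$
with an absolute $c_1>0$.

Now expand $\varrho\le G^2+2G\Xi+\iota\Xi^2$. The Gagliardo--Nirenberg
inequalities give
\begin{gather*}
\int(k_\iota\ast G^2)\,G\Xi\lesssim\|G\|_{L^8}^2\|G\|_{L^4}\tau
\lesssim p\tau,\\
[G\Xi]_\iota^2\lesssim\|G\|_{L^4}^2\tau^2\lesssim p\tau+\tau^2 .
\end{gather*}
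For $\iota=1$, the terms containing $\Xi^2$ are $O(\tau^2)$, because
$k_1\le1$. Also $\sk\ge(1-\tau)^2$, so $1\le\sk(1+C\tau)$. Therefore
$$E_*[\varrho]_\iota^2
\le\sk\Big(p\big(1-c_1\min(p,1)\big)+Cp\tau+C\tau^2\Big).$$
If $\tau_0$ is small, then $Cp\tau\le\frac{c_1}2p\min(p,1)+C'\tau^2$ with $C'$
absolute. Recall that $\sS=p+m'^2\tau^2$. Distinguishing the cases
$m'^2\tau^2\le p$ and $m'^2\tau^2>p$, we see that for large $m'$ the outer
bracket is at most $\sS(1-c_2\min(\sS,1))$, with $c_2>0$ absolute. Since
$\sk\ge\frac14$, the claim follows.
\end{proof}

\subsection{Choice of $G$, $H$ and $\Xi$}
For both values of $\iota$ let
$$H^2=\frac2\lambda\int_0^\infty|W|^2dz,\qquad\text{so that}\qquad
\rho\le H\sqrt{\lambda n}.$$

For $\iota=0$ let $\vartheta=1$ and
$$G=\sqrt{\lambda n},\qquad
\Xi^2=2\lambda\int_0^\infty|U-W/\lambda|^2dz .$$
Then $\rho\le GH$ and $|G-H|\le\Xi$. So \eqref{hyp} holds with
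$\varrho=\rho$.

For $\iota=1$ let $\vartheta\in[0,1]$ be a fixed smooth function of $\ell/L$,
equal to $1$ for $\ell\ge0$ and to $0$ for $\ell\le-L$. Let
$$G=|g|,\qquad\Xi=|g-u|+\Xi_1,\qquad
\Xi_1^2=2\lambda\int_0^\infty|U-e^{-\lambda z}u|^2dz .$$
Then $\sqrt{\lambda n}\le|u|+\Xi_1$, so $|u|^2\le H(|u|+\Xi_1)$. This implies
$|u|\le H+\Xi_1$, and again \eqref{hyp} holds with $\varrho=\rho$.

To estimate $\Xi_1$, fix $x$ and let
$h(z)=\big(e^{-z\omega}(\lambda(x)w-u)\big)(x)$. At the point $x$ we have
$\partial_zU+\lambda U=-h'$, and hence
$$U-e^{-\lambda z}u=-\int_0^ze^{-\lambda(z-z')}h'(z')\,dz' .$$
Since $\lambda\in S_d(\lambda)$, the kernel bounds of Section \ref{S2} give
$$|h|+z|h'|\le\mathcal N:=\cM(g-u)+C_\Lambda\lambda d^{-1}\cM w .$$
Integrate by parts on $[0,z]$ if $\lambda z\le1$, and on $[0,z/2]$ otherwise.
This gives $|U-e^{-\lambda z}u|\lesssim\mathcal N\min(1,(\lambda z)^{-1})$,
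and so $\Xi_1\lesssim\mathcal N$. The weight $\theta/\lambda$ is temperate
with absolute constants. Thus there is an absolute $C_0\ge1$ such that
\begin{equation}\label{Xi}
\int\frac\theta\lambda\,\Xi^2
\le C_0^2\int\frac\theta\lambda|g-u|^2+C_\Lambda\cR .
\end{equation}
We take $m'=m/C_0$ for both values of $\iota$, and require $m_0\ge C_0m_1$.

Let $\nabla_*$ be the full gradient on $|x|\le2\sqrt\delta R$ and its angular
part elsewhere. Define
$$\fs=\lambda^{-1}\big(|\nabla_*G|^2+m'^2\Xi^2\big).$$
We claim that
\begin{equation}\label{sbound}
\int\vartheta^2\fs\le
\begin{cases}
(2+C\sqrt\delta)\int\fb+C_\delta R^{-2},&\iota=0,\\
(2+C\sqrt\delta)\cH+C_\Lambda\cR+C_\delta R^{-3/2},&\iota=1.
\end{cases}
\end{equation}
Consider $\iota=1$. Since $\eta$ points in the radial direction and $\lambda$
is radial, the angular gradient of $G$ is at most $\lambda|Dw-\eta u|$. On
$|x|\le2\sqrt\delta R$ we have $|\nabla\lambda|\lesssim\lambda/R$, and the
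diamagnetic inequality gives
$$\big|\nabla|w|\big|\le|(D-\lambda\eta)w|
\le|Dw-\eta u|+C\sqrt\delta\,|mw-\beta u| .$$
Hence, everywhere,
$$\lambda^{-1}\big(|\nabla_*G|^2+m^2|g-u|^2\big)
\le(2+C\sqrt\delta)\fh+C_\delta R^{-2}G^2/\lambda .$$
Now use $\vartheta^2\le\theta$, \eqref{Xi}, and
$\int G^2/\lambda=\int\lambda|w|^2\le C_\delta R^{1/2}$. For $\iota=0$ the
same pointwise computation applies, with the $L^2_z$-valued pair
$\sqrt2\,(U,W)$ in place of $(w,u)$. In that case
$\int G^2/\lambda=\int n\le C$. This proves \eqref{sbound}.

\subsection{Localization}
Choose $\chi_0\in C_c^\infty(B(0,1))$ with $0\le\chi_0\le1$ and
$\int\chi_0^2\le(1+\delta)\int\chi_0^4$. For $y\in\R^3$ set
$$\chi_y(x)=\chi_0\Big(\frac{x/R-y}\delta\Big),\qquad
d\varsigma(y)=\frac{dy}{\delta^3\int\chi_0^4}.$$
Then $\int\chi_y^4\,d\varsigma=1$ and $\int\chi_y^2\,d\varsigma\le1+\delta$.
Moreover,
$$\int\chi_y^2(x)\chi_y^2(x')\,d\varsigma
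=1-\frac12\int\big(\chi_y^2(x)-\chi_y^2(x')\big)^2d\varsigma
\ge1-C_\delta\frac{|x-x'|^2}{R^2}.$$
Consequently
\begin{equation}\label{win}
[\vartheta^2\rho]_\iota^2
\le\int[\chi_y^2\vartheta^2\rho]_\iota^2\,d\varsigma(y)+C_\delta R^{-2}.
\end{equation}

Fix $y$ and let $\chi=\chi_y\vartheta$. On the ball $B(Ry,R\delta)$ we
introduce coordinates $(r,\zeta)\in\R\times\R^2$. If $|y|\le\sqrt\delta$, we
use Cartesian coordinates. Otherwise we take
$$r=|x|,\qquad\zeta=(1-\sqrt\delta)|y|R\,\Pi(x/|x|),$$
where $\Pi$ is the orthogonal projection onto $y^\perp$. In both cases
\begin{gather*}
|\zeta-\zeta'|\le|x-x'|,\qquad dx=(1+O(\sqrt\delta))\,dr\,d\zeta,\\
|\nabla_\zeta F|\le(1+C\sqrt\delta)|\nabla_*F| .
\end{gather*}
On each slice $r=\mathrm{const}$, the function $\vartheta$ is constant, and
$\lambda=(1+O(\delta))\lambda_r$ for a number $\lambda_r\ge m$. As $k_\iota$
is decreasing, every $\varrho\ge0$ supported in the ball satisfies
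\begin{equation}\label{slice}
[\varrho]_\iota\le(1+C\sqrt\delta)\int[\varrho(r,\cdot)]_\iota\,dr .
\end{equation}
On almost every slice, Lemma \ref{planar} applies to $\chi G$, $\chi H$,
$\chi\Xi$ and $\chi^2\rho$. Let $\sk(r)$ and $\sS(r)$ be the corresponding
quantities, and put
$$\cD=\int\lambda_r\min(\sS,\sk)\,dr .$$
By \eqref{slice} and Cauchy--Schwarz,
\begin{equation}\label{prod}
E_*[\chi^2\rho]_\iota^2\le(1+C\sqrt\delta)
\Big(\int\lambda_r\sk\,dr-c\cD\Big)\int\frac{\sS}{\lambda_r}\,dr .
\end{equation}

\subsection{From kinetic to total energy}
We claim that, if $m_0$ is large enough,
\begin{equation}\label{KE}
\int\lambda_r\sk\,dr-c\cD\le E+C\sqrt\delta+C_\delta L^{-1}.
\end{equation}
By \eqref{equi},
$$\int\lambda_r\sk\,dr\le\int\chi^2\en+C\sqrt\delta+C_\delta L^{-1}.$$
By \eqref{caseb} and $m\rho\le\en$,
$$\tfrac12[\rho]_0^2-\tfrac12[\chi^2\rho]_0^2
\le\int(1-\chi^2)\Phi\rho\le\int(1-\chi^2)\en .$$
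This says that $\int\chi^2\en\le E+\frac12[\chi^2\rho]_0^2$. So \eqref{KE}
follows once we show
\begin{equation}\label{pot}
[\chi^2\rho]_0^2\lesssim\cD/m .
\end{equation}

Call a slice good if $\sS\le\sk$, and bad otherwise. Write
$\chi^2\rho=\varrho_1+\varrho_2+\varrho_3$. Here $\varrho_1$ is the
restriction to the bad slices, and $\varrho_2$ and $\varrho_3$ are the
restrictions to the parts of the good slices where $\Xi\le G$ and $\Xi>G$,
respectively.

For $\varrho_1$ we use $\rho\le\sqrt n\,\sqrt\lambda H$ and
$$\|\sqrt n\|_{L^3}^2\lesssim\|\sqrt n\|_{L^2}\|\nabla\sqrt n\|_{L^2}
\le K/m .$$
The Hardy--Littlewood--Sobolev inequality in $\R^3$ then gives
$$[\varrho_1]_0^2\lesssim\|\varrho_1\|_{L^{6/5}}^2
\lesssim\frac1m\int_{\mathrm{bad}}\lambda_r\sk\,dr\le\frac\cD m .$$
Next, $\varrho_2\le4\chi^2G^2$ by \eqref{hyp}, and
$\|\chi G\|_{L^2_\zeta}\le2\sqrt\sk$ on good slices. By \eqref{slice} and
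\eqref{GN},
$$[\varrho_2]_0^2\lesssim\Big(\int_{\mathrm{good}}\sqrt{\sk\sS}\,dr\Big)^2
\le\int\lambda_r\sk\,dr\int_{\mathrm{good}}\frac\sS{\lambda_r}\,dr
\lesssim\frac\cD{m^2}.$$
Finally, $\varrho_3\le\min(\rho,4\chi^2\Xi^2)$, so
$$[\varrho_3]_0^2\le\|\Phi\|_{L^\infty}\int\varrho_3
\lesssim\frac1{m^2}\int_{\mathrm{good}}\sS\,dr\le\frac\cD{m^3}.$$
This proves \eqref{pot}, and hence \eqref{KE} for an absolute choice of $m_0$.

\subsection{Conclusion}
The last factor in \eqref{prod} satisfies
$$\int\frac\sS{\lambda_r}\,dr\le(1+C\sqrt\delta)\int\chi_y^2\vartheta^2\fs
+C_\delta R^{-2}\int_{B(Ry,R\delta)}\frac{G^2}\lambda .$$
Insert this and \eqref{KE} into \eqref{prod}, and integrate with respect to
$d\varsigma(y)$. By \eqref{win},
$$[\vartheta^2\rho]_\iota^2
\le\frac{E+C\sqrt\delta+C_\delta L^{-1}}{E_*}\int\vartheta^2\fs
+C_\delta R^{-2}\Big(1+\int\frac{G^2}\lambda\Big).$$
Since $E<E_*$, we can choose first $\delta$ small and then $L$ large. For
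$\iota=0$, \eqref{sbound} then gives the first inequality of Lemma
\ref{keylemma}. For $\iota=1$ it gives the second inequality with
$\vartheta^2\rho$ in place of $\rho$. The remaining part of the density
satisfies
$$[(1-\vartheta^2)\rho]_1^2\le\Big(\int_{\ell\le0}\rho\Big)^2
\le2K\int_{\ell\le0}n\lesssim\cF .$$
The triangle inequality for $[\,\cdot\,]_1$ completes the proof, after
decreasing $\varepsilon$.\qed

\end{document}
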